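\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\baselineskip=17pt

\title{Extreme values of $L$-functions at $1$ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study how large $L(1,\chi)$ can be when $\chi$ is a character of $\F_q[X]$ and $q$ is fixed. For odd $q$ we improve Littlewood's bounds for every quadratic character, replacing the factor $2$ given by the Riemann Hypothesis with $18^{1/5}=1.782\ldots$. This rests on an estimate for character sums over $\F_Q$ of polynomials of degree up to about $Q^{2/3}$, whereas Weil's estimate stops at $Q^{1/2}$. In the other direction, we show that extrapolating the large deviations of the random model can give the wrong answer. The analogue of the Granville--Soundararajan conjecture for $|\zeta(1+it)|$ is false for every $q$, and the analogue of the third Montgomery--Vaughan conjecture is false for every even $q$.
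\end{abstract}

\maketitle

\section{Introduction}

In this paper we examine, over function fields, the two standard guides to the extreme values of $L$-functions at $1$: the Riemann Hypothesis and the random Euler product. We show that the bound given by the first can be improved, and that the prediction given by the second can fail.

Littlewood \cite{Li} proved, assuming the Generalized Riemann Hypothesis, that
\begin{equation}\label{Littlewood}
\frac{(1+o(1))\zeta(2)}{2e^{\gamma}\log\log|d|}\leq L(1,\chi_d)\leq (2+o(1))e^{\gamma}\log\log|d|
\end{equation}
for fundamental discriminants $d$. The known extreme values miss these bounds by a factor of $2$, and this gap has stood since 1928. The probabilistic approach is to estimate the frequency of large values in as long a range as possible, and then to extrapolate to the point where the expected number of examples drops below one. In this way Montgomery and Vaughan \cite{MV} arrived at their third conjecture, that for each $\epsilon>0$ only finitely many $d$ satisfy
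\begin{equation}\label{MVconj}
L(1,\chi_d)>e^{\gamma}\big(\log\log|d|+(1+\epsilon)\log\log\log|d|\big).
\end{equation}
Similarly, Granville and Soundararajan \cite{GS1,GS2} conjectured that
\begin{equation}\label{GSconj}
\max_{T\leq t\leq 2T}|\zeta(1+it)|=e^{\gamma}\big(\log\log T+\log\log\log T+O(1)\big).
\end{equation}
Granville and Lamzouri \cite{GL} placed the underlying large deviation estimates in a general framework. Such estimates count the members of a family with large values, but they cannot exclude a sparse set of exceptions. Our results concern precisely those exceptions.

\subsection{Quadratic characters}
Let $q$ be odd, and let $D\in\F_q[X]$ be squarefree of degree $m\geq1$. For a monic irreducible $P$ put $|P|=q^{\deg P}$ and $\chi_D(P)=\big(\frac DP\big)$, and let $L(s,\chi_D)=\prod_P(1-\chi_D(P)|P|^{-s})^{-1}$. The degree $m$ plays the role of $\log|d|$. If $\lambda_n$ is the quadratic character of $\F_{q^n}$, then
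\begin{equation}\label{logL}
\log L(1,\chi_D)=\sum_{n\geq1}\frac{B_D(n)}{n},\qquad\text{where}\quad B_D(n):=\frac1{q^n}\sum_{x\in\F_{q^n}}\lambda_n(D(x)).
\end{equation}
Here the Riemann Hypothesis is a theorem of Weil, and it gives (see \cite[Theorem 5.41]{LN})
\begin{equation}\label{Weil}
|B_D(n)|\leq (m-1)q^{-n/2}.
\end{equation}
Hence the terms with $n>2\log_q m$ are negligible, where $\log_q$ is the logarithm to base $q$. Estimating the other terms trivially yields the analogue of \eqref{Littlewood}, with $\log_q m$ in place of $\log\log|d|$ and $\zeta_q(2)=q/(q-1)$ in place of $\zeta(2)$. Bounds of this kind appear in \cite{Sh,XZ,Lu}, and as far as we know the factor $2$ has not been improved in the literature.

\begin{thm}\label{thm:L}
Fix an odd prime power $q$. For every squarefree $D\in\F_q[X]$ of degree $m$ we have, as $m\to\infty$,
\[
\frac{(1+o(1))\,\zeta_q(2)}{18^{1/5}\,e^{\gamma}\log_q m}\leq L(1,\chi_D)\leq\big(18^{1/5}+o(1)\big)e^{\gamma}\log_q m .
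\]
\end{thm}

We deduce this from an estimate for $B_D(n)$ in a range where \eqref{Weil} is worse than trivial.

\begin{thm}\label{thm:B}
For each $\eta>0$ there is a constant $C=C(\eta)$ with the following property. Let $q$ be odd and let $D\in\F_q[X]$ be squarefree of degree $m\geq1$. Then
\[
|B_D(n)|\leq \tfrac35+\eta
\]
for all but at most one of the integers $n\geq3$ for which $q^{\lfloor 2n/3\rfloor}\geq Cm$.
\end{thm}

The exceptional value of $n$ really can occur, as we will see in Example 3.

\subsection{The probabilistic prediction}
Lumley \cite{Lu} studied the distribution of $L(1,\chi_D)$ and conjectured that its maximum in degree $m$ is
\begin{equation}\label{prediction}
e^{\gamma}\big(\log_q m+\log_q\log_q m+O(1)\big).
\end{equation}
Darbar \cite{Da} has confirmed the large deviation estimate behind this conjecture almost up to the point \eqref{prediction}. The reasoning is that the model exceeds $e^\gamma\tau$ with probability $\exp(-\Theta(q^{\tau}/\tau))$, while the family has $\exp(\Theta(m))$ members.

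The same reasoning applies to the following family, and again predicts \eqref{prediction}. Let $q$ be any power of a prime $p$, and fix a nontrivial additive character $\psi$ of $\F_q$. Given $f\in\F_q[X]$ of degree $m$ prime to $p$, define for monic $G$
\[
\chi_f(G)=\psi\Big(\sum_{G(x)=0}f(x)\Big),
\]
with roots counted according to multiplicity. This is a completely multiplicative function which depends only on the degree and the top $m+1$ coefficients of $G$. Such characters are called short interval characters, and they are the function field counterparts of $n^{it}$. When $q$ is even and $\psi=(-1)^{\Tr_{\F_q/\F_2}}$, $\chi_f$ is the quadratic character attached to the hyperelliptic curve $y^2+y=f(x)$.

\begin{thm}\label{thm:Omega}
Fix any prime power $q$ and any $c$ with $0<c<2/e$. For every large integer $h$ there is an $f\in\F_q[X]$, of degree $m$ prime to $p$ with $q^{h/2}<m<q^h$, such that
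\[
|L(1,\chi_f)|\geq e^{\gamma}\big(h+c\sqrt h\big)\geq e^{\gamma}\Big(\log_q m+c\sqrt{\log_q m}\Big).
\]
\end{thm}

Thus the secondary term $\log_q\log_q m$ in \eqref{prediction} is not even of the right order of magnitude for this family. The analogue of \eqref{GSconj} fails for every $q$, and for even $q$ the analogue of \eqref{MVconj} holds for infinitely many quadratic characters.

\begin{rem}
We do not reach the expected constant $1$ in Theorem \ref{thm:L}. Theorem \ref{thm:Omega} uses wild ramification, so it does not contradict Lumley's conjecture for odd $q$. Both proofs depend on the Frobenius map, and neither says anything about \eqref{Littlewood}, \eqref{MVconj} or \eqref{GSconj} over $\mathbb Q$.
\end{rem}

The paper is organized as follows. Section 2 contains applications and an example. In section 3 we study polynomials on three surfaces defined by powers of Frobenius. In section 4 we use them to bound from below the number of $x$ at which $\lambda_n(D(x))$ differs from a given sign. Theorems \ref{thm:L} and \ref{thm:B} are proved in section 5, and Theorem \ref{thm:Omega} in section 6.

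Our method descends from that of Stepanov \cite{St} and Bombieri \cite{Bo}. Their argument can be viewed as splitting $D^{(Q-1)/2}$ into two factors, each of small degree in a suitable Frobenius conjugate of $X$. We split it into three. The use of a polynomial vanishing on the set of ``errors'' comes from Berlekamp--Welch decoding and the bivariate test of Polishchuk and Spielman \cite{PS}; Kopparty \cite{Ko} has combined such decoding with Stepanov's method inside Weil's range. Lemma \ref{duality} is a duality of Cayley--Bacharach type (see \cite{EGH}). In section 6 we exploit the link between trace functions and the digit sums of exponents, which is familiar in coding theory (see for instance \cite{KL}).

\section{Examples and applications}

\subsection*{Example 1: Class numbers}
If $m=2g+1$, then the Jacobian $J$ of the curve $y^2=D(x)$ has $q^gL(1,\chi_D)$ rational points (see \cite{Ro}). By Theorem \ref{thm:L}, every such curve over a fixed field of odd order satisfies
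\[
\big(18^{-1/5}+o(1)\big)\frac{\zeta_q(2)\,q^g}{e^{\gamma}\log_q g}\leq \#J(\F_q)\leq\big(18^{1/5}+o(1)\big)e^{\gamma}q^g\log_q g .
\]
For even $q$ the same class number formula holds for $y^2+y=f(x)$. So Theorem \ref{thm:Omega} gives hyperelliptic curves of arbitrarily large genus with
\[
\#J(\F_q)\geq e^{\gamma}q^g\Big(\log_q g+c\sqrt{\log_q g}\Big).
\]

\subsection*{Example 2: The logarithmic derivative}
We have
\[
-\frac{L'}{L}(1,\chi_D)=(\log q)\sum_{n\geq1}B_D(n),
\]
which is at most $(2+o(1))\log m$ in absolute value by \eqref{Weil}. Using Theorem \ref{thm:B} between $\frac32\log_qm+O(1)$ and $2\log_q m$ lowers the constant from $2$ to $\frac32+\frac35\cdot\frac12=\frac95$.

\subsection*{Example 3: An exceptional value of $n$}
Let $G\in\F_q[X]$ be squarefree of degree $k\geq 1$, and let $D=G(X^{q^a}+X)$. This is squarefree of degree $m=kq^a$. It maps $\F_{q^{2a}}$ into $\F_{q^a}$, all of whose elements are squares in $\F_{q^{2a}}$. Therefore $B_D(2a)\geq1-kq^{-a}$. For large $a$, the value $n=2a$ lies in the range of Theorem \ref{thm:B} whenever $k$ is at most a small multiple of $q^{a/3}$.

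\section{Polynomials on three Frobenius surfaces}

In sections 3 to 5, $q$ is odd, $K$ is an algebraic closure of $\F_q$, and $D\in\F_q[X]$ is squarefree of degree $m\geq 1$. We fix $0<\delta\leq10^{-4}$ and put $\eps=\delta^3$. Indices are read modulo $3$. A triple $(R_1,R_2,R_3)$ of powers of $q$, with product $Q=q^n$, is \emph{admissible} if
\begin{equation}\label{admissible}
R_i\geq1/\eps\quad\text{and}\quad m\leq\eps R_iR_{i+1}\qquad\text{for } i=1,2,3.
\end{equation}
Multiplying any $R_i$ by a positive power of $q$ preserves admissibility.

Fix an admissible triple. Let $\A=K[X_1,X_2,X_3]$, write $\deg_i$ for the degree in $X_i$, and put
\[
H_i=X_i^{R_i}-X_{i+1},\qquad D_i=D(X_i).
\]
Since $D$ has coefficients in $\F_q$, we have
\begin{equation}\label{DFrob}
D_{i+1}\equiv D_i^{R_i}\pmod{H_i}.
\end{equation}
Eliminating $X_{i+1}$ identifies $\A/(H_i)$ with $K[X_i,X_{i+2}]$. Eliminating $X_{i+2}$ as well identifies $\A/(H_i,H_{i+1})$ with $K[X_i]$, and we write $F^{[i]}\in K[X_i]$ for the image of $F\in\A$. For $x\in\F_Q$ put $(x_1,x_2,x_3)=(x,x^{R_1},x^{R_1R_2})$. All three $H_i$ vanish at this point, so
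\[
F(x):=F(x_1,x_2,x_3)=F^{[i]}(x_i)\qquad\text{for each } i.
\]
Each map $x\mapsto x_i$ permutes $\F_Q$.

The image of $X_i^aX_{i+1}^bX_{i+2}^c$ in $K[X_i]$ has exponent $a+bR_i+cR_iR_{i+1}$. Therefore $F\mapsto F^{[i]}$ is injective on the polynomials with $\deg_iF<R_i$ and $\deg_{i+1}F<R_{i+1}$. For such $F$ and any real $t$,
\begin{equation}\label{degrees}
\begin{aligned}
\deg F^{[i]}<tQ\ &\Longrightarrow\ \deg_{i+2}F<tR_{i+2},\\
\deg_{i+2}F\leq tR_{i+2}\ &\Longrightarrow\ \deg F^{[i]}<(t+\eps)Q .
\end{aligned}
\end{equation}
Let $V$ be the space of $F\in\A$ with $\deg_iF<R_i$ for all $i$. Each map $F\mapsto F^{[i]}$ is a bijection from $V$ to the polynomials of degree less than $Q$.

Our first lemma glues together polynomials given on two of the surfaces.

\begin{lemma}\label{glue}
Let $0<b_1,b_2\leq1$. Suppose that $w_1\in K[X_1,X_3]$ and $w_2\in K[X_1,X_2]$ satisfy
\[
\deg_1w_1<b_2R_1R_2,\qquad \deg_1w_2<b_1R_1,\qquad w_1^{[1]}=w_2^{[1]}.
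\]
Then there is a $w\in\A$ with $w\equiv w_i\pmod{H_i}$ and $\deg_iw<b_iR_i$ for $i=1,2$.
\end{lemma}

\begin{proof}
In $w_1$ replace each $X_1^{a+bR_1}$, where $0\leq a<R_1$, by $X_1^aX_2^b$. This gives $w\equiv w_1\pmod{H_1}$ with $\deg_1w<R_1$ and $\deg_2w<b_2R_2$. In $w_2$ replace each $X_2^{b+cR_2}$, where $0\leq b<R_2$, by $X_2^bX_3^c$. This gives $w'\equiv w_2\pmod{H_2}$ with $\deg_1w'<b_1R_1$ and $\deg_2w'<R_2$. Since $w^{[1]}=w'^{[1]}$, injectivity shows that $w=w'$.
\end{proof}

\begin{lemma}\label{square}
Let $F\in\A$. Suppose that $\deg_jF\leq(2-\delta)R_j$ for both $j=i$ and $j=i+1$, and that $\deg_jF\leq(1-\delta)R_j$ for at least one of these $j$. If $F$ is a square modulo $H_i$ and a square modulo $H_{i+1}$, then $F$ is a square in $\A$.
\end{lemma}

\begin{proof}
We may assume that $i=1$ and $F\neq0$. Write $\deg_jF=c_jR_j$ and put $b_j=c_j/2+\eps\leq1$ for $j=1,2$. Let $F\equiv w_j^2\pmod{H_j}$, with $w_1\in K[X_1,X_3]$ and $w_2\in K[X_1,X_2]$. Then
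\[
\deg_1w_1\leq\tfrac12(c_1R_1+c_2R_1R_2)<b_2R_1R_2\quad\text{and}\quad\deg_1w_2\leq\tfrac12c_1R_1<b_1R_1 .
\]
The polynomials $w_1^{[1]}$ and $w_2^{[1]}$ have the same square, so we may assume that they are equal. Take $w$ from Lemma \ref{glue}. For $j=1,2$, the polynomial $F-w^2$ is divisible by $H_j$ and has degree less than $(c_j+2\eps)R_j$ in $X_j$. For at least one $j$ this is less than $R_j$, which forces $F=w^2$.
\end{proof}

We say that $v\in\A$ \emph{represents $D$ on $H_i$} if $v\equiv D_iu^2\pmod{H_i}$ for some $u\in\A$.

\begin{lemma}\label{transfer}
Suppose that $v$ represents $D$ on $H_i$, and that $H_i\nmid v$. If $vv'$ is a square in $\A$, then $v'$ represents $D$ on $H_i$.
\end{lemma}

\begin{proof}
In the unique factorization domain $K[X_i,X_{i+2}]$ we have $D_iu^2v'=w^2$ for some $w$ and some $u\neq0$. Hence $u\mid w$ and $D_iv'=(w/u)^2$. As $D_i$ is squarefree, it divides $w/u$, and the result follows.
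\end{proof}

A \emph{witness} for the triple $(R_1,R_2,R_3)$ is a nonzero $v\in V$ which represents $D$ on each of $H_1,H_2,H_3$. The next lemma shows that a witness of low degree forces the character sum to be large.

\begin{lemma}\label{witness}
If there is a witness $v$ with $\deg_3v\leq cR_3$, then $\lambda_n(D(x))$ takes one and the same value $\pm1$ for all but at most $(c+\eps)Q$ elements $x\in\F_Q$.
\end{lemma}

\begin{proof}
Write $v\equiv D_iu_i^2\pmod{H_i}$. By \eqref{DFrob} we have $D_iu_i^2\equiv D_i^{R_i}u_{i+1}^2$ modulo $(H_i,H_{i+1})$. Hence there are signs $\sigma_i$ for which
\[
u_i^{[i]}=\sigma_iD_i^{(R_i-1)/2}u_{i+1}^{[i]}.
\]
Now
\begin{equation}\label{product}
\prod_{i=1}^3D(x_i)^{(R_i-1)/2}=D(x)^{(Q-1)/2}=\lambda_n(D(x)),
\end{equation}
so $u_1(x)=\sigma_1\sigma_2\sigma_3\lambda_n(D(x))u_1(x)$ for every $x\in\F_Q$. Thus $\lambda_n(D(x))=\sigma_1\sigma_2\sigma_3$ whenever $v(x)\neq0$. Finally, $v^{[1]}$ is nonzero and has degree less than $(c+\eps)Q$ by \eqref{degrees}.
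\end{proof}

For instance, let $D=X^{q^{3b}}+X$ and $R_1=R_2=R_3=q^{2b}$, with $b$ large. Put $w_i=X_i+X_{i+1}^{q^b}$. Modulo $H_i$ we have $w_i\equiv D_i$ and $w_{i+1}\equiv w_{i+2}^{q^b}$, so $w_1w_2w_3$ is a witness. This accounts for the case $G=X$, $a=3b$ of Example 3.

\section{Estimates for the set of errors}

In this section we prove a converse to Lemma \ref{witness}. Fix an admissible triple and a sign $\sigma=\pm1$, and let
\[
E=\{x\in\F_Q:\ \sigma\lambda_n(D(x))\neq1\},\qquad |E|=dQ .
\]
Define $S_i\in K[X_i]$ by
\[
S_1=\sigma D_1^{(R_1-1)/2},\qquad S_2=D_2^{(R_2-1)/2},\qquad S_3=D_3^{(R_3-1)/2}.
\]
By \eqref{admissible}, \eqref{DFrob} and \eqref{product},
\begin{equation}\label{Sfacts}
\begin{gathered}
\deg S_i\leq\eps Q,\qquad D_iS_i^2\equiv D_{i+1}\pmod{H_i},\\
S_1(x)S_2(x)S_3(x)=\sigma\lambda_n(D(x)).
\end{gathered}
\end{equation}
Note also that $m\leq\eps Q$.

For $\alpha=(\alpha_1,\alpha_2)\in(0,\frac12]^2$, let $V(\alpha)$ be the space of $f\in V$ with $\deg_1f<\alpha_1R_1$ and $\deg_2f<\alpha_2R_2$. Its dimension is at least $\alpha_1\alpha_2Q$. Let $I(\alpha)$ be the subspace of those $f$ which vanish on $E$, and let
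\[
r(\alpha)=\dim V(\alpha)-\dim I(\alpha)\leq dQ
\]
be the dimension of the restriction of $V(\alpha)$ to $E$. We call $\alpha$ \emph{rich} if $\dim I(\alpha)\geq\delta Q$, and \emph{poor} otherwise. Decreasing the coordinates of a poor point keeps it poor, and
\begin{equation}\label{poor}
r(\alpha)>(\alpha_1\alpha_2-\delta)Q\qquad\text{if $\alpha$ is poor.}
\end{equation}

An \emph{$\alpha$-pair} consists of nonzero $u_1,u_2\in V$ such that
\[
u_1^{[1]}=S_1u_2^{[1]},\qquad\deg_2u_1<(\alpha_2+2\eps)R_2,\qquad\deg_1u_2<(\alpha_1+2\eps)R_1 .
\]
The pair is \emph{short} if $\deg u_1^{[1]}<\delta Q$.

\begin{lemma}\label{pairs}
Suppose that $\alpha$ is rich.
\begin{enumerate}
\item[(i)] There is an $\alpha$-pair $(u_1,u_2)$, and a nonzero $f\in I(\alpha)$, with $u_2^{[2]}=S_2f^{[2]}$.
\item[(ii)] There is a short $\alpha$-pair.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f\in I(\alpha)$. By \eqref{degrees}, $S_2f^{[2]}$ has degree less than $(\alpha_1+2\eps)Q$. It therefore equals $u_2^{[2]}$ for a unique $u_2\in V$, and $\deg_1u_2<(\alpha_1+2\eps)R_1$. We now impose three sets of linear conditions on $f$, each of at most $\eps Q$ equations.
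\begin{enumerate}
\item[(a)] $S_3$ divides $f^{[3]}$. We then define $u_1\in V$ by $S_3u_1^{[3]}=f^{[3]}$, so that $\deg_2u_1<(\alpha_2+\eps)R_2$ by \eqref{degrees}.
\item[(b)] $u_1(x)=0$ for each $x\in\F_Q$ with $D(x)=0$.
\item[(c)] $\deg u_2^{[1]}<Q-\deg S_1$.
\end{enumerate}
Since $f$ vanishes on $E$, \eqref{Sfacts} gives
\[
S_3(x)S_1(x)u_2(x)=\sigma\lambda_n(D(x))f(x)=f(x)=S_3(x)u_1(x).
\]
Thus $u_1(x)=S_1(x)u_2(x)$ when $D(x)\neq0$, and by (b) both sides vanish when $D(x)=0$. By (c), $u_1^{[1]}-S_1u_2^{[1]}$ has degree less than $Q$, so it is zero. The permitted $f$ form a space of dimension at least $(\delta-3\eps)Q$, and each nonzero one gives an $\alpha$-pair. This proves (i).

For (ii), put $M=\lfloor\delta R_3\rfloor R_1R_2$, so that $\delta Q/2\leq M\leq\delta Q$. We require in addition that the coefficient of $X_1^j$ in $u_2^{[1]}$ vanishes whenever the least nonnegative residue of $j$ modulo $M$ is at least $M-\deg S_1$. This is at most $(Q/M)\deg S_1\leq2\delta^2Q$ further conditions, so a nonzero $f$ remains. We can then write
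\[
u_2^{[1]}=\sum_k X_1^{kM}g_k,\qquad u_1^{[1]}=\sum_kX_1^{kM}S_1g_k,\qquad\text{with }\deg(S_1g_k)<M .
\]
In each sum, different values of $k$ contribute disjoint sets of monomials. Since $R_1R_2\mid M$, subtracting $kM$ from an exponent $a+bR_1+cR_1R_2$ changes neither $a$ nor $b$. Hence, for any $k$ with $g_k\neq0$, the elements of $V$ corresponding to $S_1g_k$ and $g_k$ form a short $\alpha$-pair.
\end{proof}

A short pair yields a linear relation among the values on $E$ of polynomials of low degree, in which nearly every point of $E$ takes part. This has the following consequence.

\begin{lemma}\label{duality}
Suppose that $\alpha$ is rich, that $\beta$ and $\beta'$ are poor, and that $\alpha_j+\beta_j+\beta_j'\leq1-\delta$ for $j=1,2$. Then
\[
d\geq\beta_1\beta_2+\beta_1'\beta_2'-4\delta .
\]
\end{lemma}

\begin{proof}
Let $(u_1,u_2)$ be a short $\alpha$-pair. Let $W$ be the space of $f\in V(\beta)$ such that $f^{[2]}=S_2\tilde f^{[2]}$ for some $\tilde f\in V$ with $\tilde f(x)=0$ whenever $D(x)=0$. Its codimension in $V(\beta)$ is at most $2\eps Q$.

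Take $f\in W$ and $g\in V(\beta')$. By \eqref{degrees}, both $(S_3u_1fg)^{[3]}$ and $(u_2\tilde fg)^{[2]}$ have degree less than $(1-\delta+6\eps)Q\leq Q-1$. A polynomial of degree less than $Q-1$ sums to zero over $\F_Q$. Moreover $u_1(x)=S_1(x)u_2(x)$ and $f(x)=S_2(x)\tilde f(x)$. Subtracting the two sums and using \eqref{Sfacts}, we obtain
\[
\sum_{x\in\F_Q}\big(\sigma\lambda_n(D(x))-1\big)u_2(x)\tilde f(x)g(x)=0 .
\]
Let $E'$ be the set of $x\in E$ with $D(x)u_2(x)\neq0$. Only these $x$ contribute, and since $q$ is odd,
\[
\sum_{x\in E'}\frac{u_2(x)}{S_2(x)}f(x)g(x)=0 .
\]
So the restrictions of $W$ and $V(\beta')$ to $E'$ are orthogonal for a nondegenerate bilinear form on $K^{E'}$, and their dimensions add up to at most $|E'|$.

Because the pair is short, $s:=|E\setminus E'|\leq(\delta+\eps)Q$. The two dimensions are at least $r(\beta)-2\eps Q-s$ and $r(\beta')-s$. Therefore
\[
r(\beta)+r(\beta')\leq|E|+s+2\eps Q\leq(d+2\delta)Q,
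\]
and \eqref{poor} completes the proof.
\end{proof}

\begin{corollary}\label{fifth}
If $d<\frac15-8\delta$, then at least one of $(\frac14-\delta,\frac12-\delta)$ and $(\frac12-\delta,\frac14-\delta)$ is rich.
\end{corollary}

\begin{proof}
Suppose that both are poor. The point $(0.45,0.45)$ is rich, by \eqref{poor} and the bound $r\leq dQ$. Descending in steps of $\delta$, we find $t$ with $\frac14-\delta<t\leq0.45$ such that $\alpha=(t,t)$ is rich and $(t-\delta,t-\delta)$ is poor. Choose $\beta$ and $\beta'$ from the following table.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
\text{range of }t&\beta&\beta'&\beta_1\beta_2+\beta'_1\beta'_2\\ \hline
t\geq\frac13&(t,t)&(1-2t,1-2t)&\frac15+5(t-\frac25)^2\\
0.32\leq t<\frac13&(t,t)&(t,t)&\geq0.2048\\
t<0.32&(\frac14,\frac12)&(\frac34-t,\frac12-t)&\geq0.2024
\end{array}
\]
In every case $t+\beta_j+\beta_j'\leq1$. Now subtract $2\delta$ from all four coordinates of $\beta$ and $\beta'$. Both points become poor, and the last column decreases by at most $4\delta$. Lemma \ref{duality} then gives $d\geq\frac15-8\delta$, a contradiction.
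\end{proof}

We next construct a witness from either of the points in Corollary \ref{fifth}.

\begin{proposition}\label{construct}
Suppose that $\alpha$ is rich, with $\max(\alpha_1,\alpha_2)\leq\frac12-\delta$ and $\min(\alpha_1,\alpha_2)\leq\frac14-\delta$. Then there is a witness $v'$ with
\[
\deg_1v'<(2\alpha_1+\delta)R_1,\qquad\deg_2v'<(2\alpha_2+\delta)R_2,\qquad\deg_3v'<3\delta R_3 .
\]
\end{proposition}

\begin{proof}
Put $b_j=2\alpha_j+\delta\leq 1-\delta$. Given any $\alpha$-pair $(u_1,u_2)$, let $w_j$ be the image of $D_ju_j^2$ in $\A/(H_j)$, for $j=1,2$. By \eqref{admissible},
\[
\deg_1w_1<m+2R_1+2(\alpha_2+2\eps)R_1R_2\leq b_2R_1R_2\quad\text{and}\quad\deg_1w_2<b_1R_1 .
\]
Also $w_1^{[1]}=w_2^{[1]}\neq0$, by \eqref{Sfacts}. Lemma \ref{glue} therefore attaches to the pair a nonzero $v\in\A$ with
\[
v\equiv D_ju_j^2\pmod{H_j}\quad\text{and}\quad\deg_jv<b_jR_j\qquad\text{for }j=1,2.
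\]

Let $v$ be attached to the pair $(u_1,u_2)$ in Lemma \ref{pairs}(i), and let $v'$ be attached to a short pair. Then $\deg v'^{[1]}<m+2\delta Q\leq3\delta Q$, so $\deg_3v'<3\delta R_3$ by \eqref{degrees}. It remains to show that $v'$ represents $D$ on $H_3$.

We first prove this for $v$. With $f$ as in Lemma \ref{pairs}(i),
\[
v^{[2]}=D_2S_2^2\,(f^{[2]})^2=(D_3f^2)^{[2]} .
\]
Hence the image of $v-D_3f^2$ in $\A/(H_3)=K[X_2,X_3]$ is divisible by $H_2$. Its degree in $X_2$ is less than $R_2$, so it is zero. Thus $v\equiv D_3f^2\pmod{H_3}$. Moreover $H_3\nmid v$, because $f\neq0$ and $\deg_3f<R_3$.

The product $vv'$ is a square modulo $H_1$ and modulo $H_2$. Its degree in $X_j$ is less than $2b_jR_j$, where $\max(2b_1,2b_2)\leq2-2\delta$ and $\min(2b_1,2b_2)\leq1-2\delta$. By Lemma \ref{square}, $vv'$ is a square in $\A$. Lemma \ref{transfer} now shows that $v'$ represents $D$ on $H_3$.
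\end{proof}

\section{The main theorem for character sums: Proofs of Theorems \ref{thm:L} and \ref{thm:B}}

Call $n$ \emph{exceptional} if $|B_D(n)|>\frac35+20\delta$, and call a witness \emph{small} if $\deg_iv\leq R_i/16$ for each $i$. The work of the last two sections combines to give the following criterion.

\begin{proposition}\label{criterion}
Let $(R_1,R_2,R_3)$ be admissible, with product $q^n$. Then $n$ is exceptional if and only if this triple has a small witness.
\end{proposition}

\begin{proof}
If there is a small witness, then Lemma \ref{witness} gives $|B_D(n)|\geq1-2(\frac1{16}+\eps)>\frac45$, so $n$ is exceptional.

Conversely, suppose that $n$ is exceptional, and take $\sigma$ in section 4 to be the sign of $B_D(n)$. Then $|B_D(n)|\leq1-2d+m/Q$, and so $d<\frac15-8\delta$. Corollary \ref{fifth} and Proposition \ref{construct} provide a witness of degree less than $3\delta R_3$ in $X_3$. By Lemma \ref{witness}, $\lambda_n(D(x))$ is constant outside a set of at most $4\delta Q$ points. This constant must be $\sigma$, since $d<\frac15$. Hence $d\leq4\delta$.

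It follows that $\alpha=(\frac1{40},\frac1{40})$ is rich, because $\frac1{1600}-4\delta\geq\delta$. Applying Proposition \ref{construct} with this $\alpha$ gives a small witness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $\delta=\min(\eta/20,10^{-4})$ and $C=\eps^{-3}$. Suppose that $n\geq3$ and $q^{\lfloor2n/3\rfloor}\geq Cm$. Write $q^n=R_1R_2R_3$, with each $R_i$ equal to $q^{\lfloor n/3\rfloor}$ or $q^{\lceil n/3\rceil}$. Both $R_iR_{i+1}$ and $R_i^3$ are at least $q^{\lfloor2n/3\rfloor}$, so this triple is admissible.

We claim that if $n$ and $n+k$ are both exceptional, where $k\geq1$, then so is $n+2k$. Put $R_i'=q^kR_i$ and $H_i'=X_i^{R_i'}-X_{i+1}$. By Proposition \ref{criterion} there is a small witness $v$ for $(R_1,R_2,R_3)$ and a small witness $v'$ for $(R_1',R_2,R_3)$. Their product is a square modulo $H_2$ and modulo $H_3$, and its degrees in $X_2$ and $X_3$ are at most $R_2/8$ and $R_3/8$. By Lemma \ref{square}, which places no restriction on the degree in $X_1$, $vv'$ is a square in $\A$.

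Now $v'$ represents $D$ on $H_1'$, and $H_1'\nmid v'$ since $\deg_1v'<R_1'$. So $v$ represents $D$ on $H_1'$, by Lemma \ref{transfer}. The same argument with the triple $(R_1,R_2',R_3)$ shows that $v$ represents $D$ on $H_2'$. Thus $v$ is a small witness for $(R_1',R_2',R_3)$, and $n+2k$ is exceptional by Proposition \ref{criterion}. This proves the claim.

If there were two exceptional integers in the range of the theorem, then the claim would produce an infinite arithmetic progression of them. This is impossible, since $B_D(n)\to0$ by \eqref{Weil}.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{thm:L}]
Fix $\eta>0$ and put $h=\log_qm$. Theorem \ref{thm:B} applies to all $n>N$, for a suitable integer $N=\frac32h+O_\eta(1)$. Using it for $n\leq2h$, and \eqref{Weil} for $n>2h$, we get
\begin{equation}\label{tail}
\sum_{n>N}\frac{|B_D(n)|}n\leq\Big(\frac35+\eta\Big)\log\frac43+O_\eta\Big(\frac1h\Big).
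\end{equation}
Grouping the elements of $\F_{q^n}$ by their minimal polynomials gives
\[
q^nB_D(n)=\sum_{\deg P\mid n}(\deg P)\,\chi_D(P)^{n/\deg P}.
\]
The proper prime powers of degree greater than $N$ contribute $O(q^{-N/2})$ to $\log L(1,\chi_D)$, even when taken in absolute value. Therefore
\[
\sum_{n\leq N}\frac{B_D(n)}n=-\sum_{\deg P\leq N}\log\Big(1-\frac{\chi_D(P)}{|P|}\Big)+O(q^{-N/2}).
\]
The same formula, with $\chi_D$ and $B_D$ replaced by $1$, shows that
\[
\prod_{\deg P\leq N}(1-1/|P|)^{-1}\sim e^{\gamma}N,\quad\text{and so}\quad\prod_{\deg P\leq N}(1+1/|P|)^{-1}\sim\frac{\zeta_q(2)}{e^{\gamma}N}.
\]
The Euler product for $\chi_D$ over $\deg P\leq N$ lies between these two products. We combine this with \eqref{logL} and \eqref{tail}, and let $\eta\to0$. The result follows since $\frac32\big(\frac43\big)^{3/5}=18^{1/5}$.
\end{proof}

\section{Using digit sums: Proof of Theorem \ref{thm:Omega}}

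Now $q$ is any prime power. Write $\Tr_n$ for the trace from $\F_{q^n}$ to $\F_q$, and put
\[
B_f(n)=\frac1{q^n}\sum_{x\in\F_{q^n}}\psi(\Tr_nf(x)).
\]
If $\deg f=m$ is prime to $p$, then Weil's theorem (see \cite[Theorem 5.38]{LN}) gives
\begin{equation}\label{WeilAS}
|B_f(n)|\leq(m-1)q^{-n/2},\qquad\text{and so}\qquad\log L(1,\chi_f)=\sum_{n\geq1}\frac{B_f(n)}n .
\end{equation}

Making $\Tr_nf$ vanish identically for all $n\leq N$ costs about $q^N/N$ linear conditions on $f$. Comparing this with the number of coefficients of $f$ leads to \eqref{prediction}. We do better by working in a sparse space of polynomials, on which the number of independent conditions is smaller still.

\begin{proposition}\label{space}
Let $0<c<2/e$, let $h$ be large, and put $N=\lceil h+c\sqrt h\,\rceil$. There is an $\F_q$-vector space $\mathcal F\subset\F_q[X]$, of dimension at least $h$, with the following properties.
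\begin{enumerate}
\item[(i)] Every nonzero $f\in\mathcal F$ has degree less than $q^h$ and congruent to $1$ modulo $q$.
\item[(ii)] $\Tr_nf(x)=0$ for all $f\in\mathcal F$, all $n\leq N$ and all $x\in\F_{q^n}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $s(j)$ be the sum of the base $q$ digits of $j$. For $k\geq0$, let $J_k$ be the set of positive integers $j<q^h$ with $j\equiv1\pmod q$ and $s(j)\leq k$, and put $a_k=|J_k|$. We consider the polynomials $f=\sum_{j\in J_k}c_jX^j$ with $c_j\in\F_q$, all of which satisfy (i).

Fix $n$, and let $j'$ be the integer with $1\leq j'\leq q^n-1$ and $j'\equiv j\pmod{q^n-1}$. Then $x^j=x^{j'}$ on $\F_{q^n}$. We obtain $j'$ from $j$ by repeatedly adding together blocks of $n$ digits, so $s(j')\leq s(j)$. Regard $j'$ as a string of $n$ digits. Rotating this string multiplies $j'$ by a power of $q$ modulo $q^n-1$, and so does not change the function $\Tr_n(x^{j'})$. Therefore $\Tr_nf$ vanishes on $\F_{q^n}$ provided that, for each rotation class, the sum of the $c_j$ with $j'$ in that class is zero.

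Let $b_k$ be the total number of rotation classes of strings of length at most $N$ and digit sum at most $k$. We have shown that (ii) follows from $b_k$ linear conditions. It therefore suffices to find $k$ with $a_k-b_k\geq h$.

Put $\phi(z)=1+z+\dots+z^{q-1}$ and take $z=e/\sqrt h$. Then
\begin{equation}\label{agen}
(1-z)\sum_{k\geq0}a_kz^k=z\phi(z)^{h-1}.
\end{equation}
A rotation class of length $n$ contains $n$ strings, unless its strings are $\ell$-fold repetitions for some $\ell\geq2$ dividing $n$. Giving each string the weight $z^{\text{digit sum}}$, the $\ell$-fold repetitions have total weight
\[
\phi(z^\ell)^{n/\ell}\leq\phi(z^2)^{N/2}\ll1 .
\]
Hence
\begin{equation}\label{bgen}
(1-z)\sum_{k\geq0}b_kz^k\leq\sum_{n\leq N}\frac{\phi(z)^n}{n}+O(N^2)=(1+o(1))\frac{\phi(z)^N}{Nz}.
\end{equation}
Here we used that $\phi(z)=1+z+O(z^2)$, so that the terms with $n\leq N-h^{3/4}$ are negligible and $\phi(z)^N\geq e^{\sqrt h}$.

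The ratio of the right side of \eqref{bgen} to the right side of \eqref{agen} is
\[
(1+o(1))\frac{\phi(z)^{N-h}}{Nz^2}=e^{ce-2}+o(1),
\]
and $e^{ce-2}<1$. Since \eqref{agen} exceeds $e^{\sqrt h}$, we conclude that $\sum_k(a_k-b_k-h)z^k>0$ for large $h$. So $a_k-b_k>h$ for some $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Omega}]
Take $N$ and $\mathcal F$ from Proposition \ref{space}. For every $f\in\mathcal F$ we have $B_f(n)=1$ for all $n\leq N$. If $f\neq0$, then \eqref{WeilAS} forces $\deg f>q^{N/2}>q^{h/2}$.

It remains to choose $f$ so that the terms with $n>N$ do no harm. For each $x\in\F_{q^n}$, the map $f\mapsto\psi(\Tr_nf(x))$ is a character of the group $\mathcal F$, so its sum over $\mathcal F$ is either $0$ or $|\mathcal F|$. Hence $\sum_{f\in\mathcal F}B_f(n)\geq0$. Removing the term $f=0$, for which $B_f(n)=1$, we obtain
\[
\sum_{\substack{f\in\mathcal F\\ f\neq0}}\ \sum_{N<n\leq3h}\frac{B_f(n)}n\geq-\sum_{N<n\leq3h}\frac1n\geq-2 .
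\]
As $|\mathcal F|\geq q^h$, there is a nonzero $f\in\mathcal F$ for which the inner sum has real part at least $-2/(q^h-1)$. The terms with $n>3h$ contribute $O(q^{-h/2})$, by \eqref{WeilAS}. Therefore
\[
\log|L(1,\chi_f)|\geq\sum_{n\leq N}\frac1n-O(q^{-h/2})\geq\gamma+\log N
\]
for large $h$, because $\sum_{n\leq N}1/n\geq\gamma+\log N+1/(2N+2)$. Since $N\geq h+c\sqrt h$, the theorem follows.
\end{proof}

\end{document}
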